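# The optimal constant in the spectral variation inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalues of any two complex $n\times n$ matrices $A,B$ can be paired so that paired eigenvalues differ by at most $(\|A\|+\|B\|)^{1-1/n}\|A-B\|^{1/n}$. The constant $1$ is optimal for every $n$. The best previous universal constant was $16/(3\sqrt3)\approx3.08$. We also show that the optimal universal constant in Ostrowski's analogous theorem for roots of polynomials is $2$.

## 1. Introduction

Throughout, $\|\cdot\|$ is the operator or Euclidean norm, $\|\cdot\|_2$ is the Frobenius norm, and $\|\cdot\|_1$ is the trace norm. If $A,B\in M_n(\mathbb C)$ have eigenvalues $\alpha_i,\beta_i$, counted with multiplicity, their optimal matching distance is
$$d(A,B)=\min_{\pi\in S_n}\max_i|\alpha_i-\beta_{\pi(i)}|.$$
A classical problem of perturbation theory asks for the least $C_n$ such that
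$$d(A,B)\le C_n(\|A\|+\|B\|)^{1-1/n}\|A-B\|^{1/n}.\tag{1}$$
Bounds of this type were the reason Bhatia and Friedland [BF] computed the norm of the derivative of $A\mapsto\wedge^kA$. That work was continued by Bhatia, Grover and Jain [BGJ].

### Previous results

- The bounds of Ostrowski [O] and of [BF] have constants that grow with $n$.
- Elsner [E] proved (1) with constant $1$ for the smaller *Hausdorff* distance between the spectra.
- Phillips [P] first proved that $C_n$ is bounded.
- Bhatia, Elsner and Krause [BEK] proved $C_n\le2^{2-1/n}$. Krause [K] lowered the constant to $16/(3\sqrt3)$, with smaller values for individual $n$.
- Müller-Hermes and Szehr [MS] obtained constants tending to $2$ for sufficiently small perturbations, with $2\max(\|A\|,\|B\|)$ in place of $\|A\|+\|B\|$. They record the value of $C_n$ as unknown and Krause's bound as the best general one.

### New results

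**Theorem 1.** *For all $n$ and all $A,B\in M_n(\mathbb C)$,*
$$d(A,B)\le(\|A\|+\|B\|)^{1-1/n}\|A-B\|^{1/n}.$$

Equality holds for $A=I$, $B=-I$. Thus $C_n=1$ for every $n$.

In [MS] the limit $2$ is called optimal, on the basis of a quoted lower bound $2^{1-1/n}$. This is the lower bound that $A=I$, $B=-I$ gives when $\|A\|+\|B\|$ is replaced by $\max(\|A\|,\|B\|)$. It does not apply in the normalization (1). The short remark in Section 2 shows this independently of the main proof.

For monic polynomials $f,g$ of the same degree, let $d(f,g)$ be the optimal matching distance between their roots.

**Theorem 2.** *Suppose $f=z^n+\sum_{j=1}^na_jz^{n-j}$ and $g=z^n+\sum_{j=1}^nb_jz^{n-j}$ have all their roots in $|z|\le R$. Then*
$$d(f,g)\le2^{1-1/n}\Big(\sum_{j=1}^n|a_j-b_j|R^{n-j}\Big)^{1/n}.$$

Ostrowski's factor was $2n-1$. The factors in [BEK] and [K] are about $4$ and $3.08$. No constant below $2$ works for all $n$, as is known from [BEK]; an example is included in Section 6.

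The earlier proofs follow eigenvalue curves from $A$ to $B$ and use Chebyshev-type inequalities. We use Hall's theorem and intersecting subspaces. For normal matrices this idea goes back to Bhatia, Davis and McIntosh [BDM], and it was recently used by Tang [T]. The main new ingredient is the following bound for the Sylvester equation with non-normal coefficients.

**Theorem 3.** *Let $S\in M_k$ and $T\in M_l$ be contractions. Let $a,b>0$ with $a+b=1$, and let $0<\delta<1$. Suppose that $|a-b|\le\delta^{k+l-1}$, and that $|ax+by|\ge\delta$ for all eigenvalues $x$ of $S$ and $y$ of $T$. Then every $k\times l$ matrix $X$ satisfies*
$$\|aSX+bXT\|\ge\delta^{k+l-1}\|X\|.$$

## 2. Theorem 3 implies Theorem 1

We use Hall's theorem in its Frobenius–König form. If two $n$-tuples $(\alpha_i),(\beta_j)$ have matching distance at least $\delta$, there are index sets $I,J$ with
$$|I|+|J|=n+1,\qquad|\alpha_i-\beta_j|\ge\delta\quad(i\in I,\ j\in J).\tag{2}$$

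The case $A=B=0$ is trivial. Otherwise put $a=\|A\|$, $b=\|B\|$, and scale so that $a+b=1$. Then $d(A,B)\le1$. If Theorem 1 fails, choose $\delta<d(A,B)$ with $\|A-B\|<\delta^n$. Then $|a-b|<\delta^n<1$, so $a,b>0$.

Take $I,J$ as in (2), of sizes $k,l$. Schur's theorem gives isometries $W\in\mathbb C^{n\times k}$ and $Z\in\mathbb C^{n\times l}$ with
$$W^*A=A_1W^*,\qquad BZ=ZB_1,$$
where $A_1$ has eigenvalues $(\alpha_i)_{i\in I}$ and $B_1$ has eigenvalues $(\beta_j)_{j\in J}$. Since $k+l>n$, the ranges of $W$ and $Z$ share a unit vector. Hence $X=W^*Z$ has norm $1$. The contractions $S=A_1/a$ and $T=-B_1/b$ satisfy
$$aSX+bXT=W^*(A-B)Z.$$
Theorem 3 gives $\|A-B\|\ge\delta^n$, a contradiction. ∎

**Remark.** The Frobenius version of Theorem 3 is much easier. Take $S$ upper triangular and $T$ lower triangular. The map $X\mapsto aSX+bXT$ is a contraction for $\|\cdot\|_2$. It is block triangular with respect to the $n=k+l-1$ antidiagonals of $X$, and each diagonal block has least singular value at least $\delta$.

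The least singular value of a block triangular contraction is at least the product of those of its diagonal blocks. For two blocks, compress to the directions of the two components of a vector and of their images under the diagonal blocks, and take the $2\times2$ determinant. The general case follows by induction.

Thus $\|W^*(A-B)Z\|_2\ge\delta^n$. This matrix has rank at most $\lceil n/2\rceil$, so already $C_n\le\lceil n/2\rceil^{1/(2n)}\le2^{1/6}$. Sections 3–5 remove the remaining factor.

## 3. Three lemmas

From now on $a,b>0$ and $a+b=1$. We use the standard facts
$$\|L^{-1}\|\le\frac{\|L\|^{k-1}}{|\det L|}\qquad(L\in M_k\text{ invertible}),\tag{3}$$
$$\|aw+bw'\|^2=a\|w\|^2+b\|w'\|^2-ab\|w-w'\|^2.\tag{4}$$

**Lemma 4.** *If $\begin{pmatrix}x&\mathbf c\\0&S'\end{pmatrix}$ is a square contraction with $x$ a scalar, then $\|\mathbf c\|^2\le(1-|x|^2)(1-|\det S'|^2)$.*

*Proof.* If $|x|=1$, then $\mathbf c=0$. Otherwise let $w$ be a unit vector. Since $\|S'w\|\ge|\det S'|$, every scalar $z$ satisfies
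$$|xz+\mathbf cw|^2-|z|^2\le1-|\det S'|^2.$$
Take $z=\bar x\,\mathbf cw/(1-|x|^2)$. ∎

The next lemma refines (3). It says that the row vectors $u^*(aS+by)^{-1}$ can only be large near one direction, which does not depend on $y$.

**Lemma 5.** *Let $S\in M_{p+1}$ be a contraction, $p\ge1$. Let $u$ be a unit vector and $x\in\mathbb C$. There is a unit vector $f$ with the following property. Suppose $L=aS+by$ is invertible, and $\kappa\ge0$ satisfies*
$$ab|x-y|^2\le\kappa\,(b|x|^2+a|y|^2).$$
*Then, with $g=a+b|y|^2$, every vector $w$ satisfies*
$$|\det L|^2\,|u^*L^{-1}w|^2\le g^p\big((1-\kappa)|f^*w|^2+\kappa\|w\|^2\big).$$

*Proof.* Choose $f$ orthogonal to $(aS+bx)(u^\perp)$, and let $\Pi=I-ff^*$. Choose an orthonormal basis $h_1,\dots,h_p$ of $u^\perp$ with $h_2,\dots,h_p\perp f$. For $h\perp u$ we have
$$f^*Lh=b(y-x)f^*h,\qquad af^*(S-y)h=-(bx+ay)f^*h.$$
So $Lh_2,\dots,Lh_p\perp f$. By (4), $\|Lh_i\|^2\le g$ for all $i$, and
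$$\|Lh_1\|^2\le g-\tfrac ba|bx+ay|^2|f^*h_1|^2.$$
Put $\theta=\frac ba(b|x|^2+a|y|^2)|f^*h_1|^2$. Since $|bx+ay|^2+ab|x-y|^2=b|x|^2+a|y|^2$, we get
$$\|\Pi Lh_1\|^2\le g-\theta,\qquad|f^*Lh_1|^2\le\kappa\theta.$$

By Cramer's rule, $|\det L|\,|u^*L^{-1}w|=|\det(w,Lh_1,\dots,Lh_p)|$. Expand along the $f$-coordinate and apply Hadamard's inequality. This bounds the determinant by
$$g^{(p-1)/2}\big(|f^*w|\sqrt{g-\theta}+\|\Pi w\|\sqrt{\kappa\theta}\big)\le g^{p/2}\big(|f^*w|^2+\kappa\|\Pi w\|^2\big)^{1/2}.\qquad∎$$

### Scalar notation

For integers $p\ge q\ge1$ and $0<\delta<1$, put
$$r=\delta^2,\qquad\mu=1-r,\qquad U=r^p,\qquad V=r^q,\qquad\tau=\delta^{p+q}.$$
Then $U\le\tau\le V$, $UV=\tau^2$, and
$$q\mu V/r\le1-V.\tag{5}$$
For $\xi\in[0,1]$ define
$$P_p(\xi)=\mu\sum_{i=0}^{p-1}r^i(1-\xi^{p-i}),\qquad\bar p=\frac{\mu}{1-r^p}\sum_{i=0}^{p-1}r^i(p-i).$$
Define $P_q$ and $\bar q$ in the same way. Jensen's inequality gives
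$$P_p(\xi)\le(1-r^p)(1-\xi^{\bar p})\le(1-r^p)(1-\xi^p).\tag{6}$$
The AM–GM inequality gives
$$p-\bar p=\sum_{i=1}^{p-1}\frac{r^i-r^p}{1-r^p}\ge(p-1)\frac{\delta^p}{1+\delta^p}.\tag{7}$$
Both hold with $q$ in place of $p$. We also write $H(t)=t\log(1/t)$. This function is concave, and it decreases on $[1/e,1]$.

**Lemma 6.** *Let $p>q\ge1$ and $|a-b|\le\delta\tau$. Let $\xi,\eta\in[0,1]$ satisfy $a\xi+b\eta\ge r$. Then at least one of the following holds:*

- **(I)** $aP_p(\xi)+bP_q(\eta)\le(1-\tau)^2$;
- **(II)** $r\ge1/e$ *and* $pU\ge\bar q\,\delta/(1+\delta)$.

The elementary proof is in Section 5.

## 4. Proof of Theorem 3

We use induction on $k+l$. By transposition we may assume $k\ge l$. If $l=1$, the result follows from (3). So let $p=k-1\ge q=l-1\ge1$.

Put $E=aSX+bXT$, and suppose for a contradiction that
$$\|X\|=1,\qquad\varepsilon:=\|E\|<\delta^{k+l-1}=\delta\tau.$$

### 4.1. Triangular form

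After unitary changes of basis, $S$ is upper triangular with diagonal $x_1,\dots,x_k$, and $T$ is lower triangular with diagonal $y_1,\dots,y_l$. We order both diagonals by increasing modulus. Let $N_S,N_T$ be the strictly triangular parts, and put
$$s_i^2=1-|x_i|^2,\quad t_j^2=1-|y_j|^2,\quad\xi=|x_1|^2,\quad\eta=|y_1|^2,\quad\lambda_{ij}=ax_i+by_j.$$
By (4), the hypothesis $|\lambda_{ij}|\ge\delta$ reads
$$as_i^2+bt_j^2+ab|x_i-y_j|^2\le\mu.\tag{8}$$
In particular $a\xi+b\eta\ge r$.

Deleting the first $i$ rows of $X$ and $E$ leaves an equation of the same type, with $k-i$ in place of $k$. The hypotheses persist. By induction, the remaining part of $X$ has norm at most $\delta^i$. The same holds for columns. Lemma 4, applied to the trailing blocks of $S$ and $T^{\mathsf T}$, therefore gives
$$\begin{aligned}
\|\mathrm{row}_i(N_SX)\|^2&\le r^is_i^2\Big(1-\prod_{i'>i}|x_{i'}|^2\Big),\\
\|\mathrm{col}_j(XN_T)\|^2&\le r^jt_j^2\Big(1-\prod_{j'>j}|y_{j'}|^2\Big).
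\end{aligned}\tag{9}$$

Fix unit vectors $u,v$ with $u^*Xv=1$.

### 4.2. The basic inequality

Let $\mathbb E$ denote the average over independent indices $i,j$ with probabilities $|u_i|^2$ and $|v_j|^2$. Put
$$z_1=\frac a\mu\mathbb E s_i^2,\qquad z_2=\frac b\mu\mathbb E t_j^2,\qquad z_3=\frac{ab}\mu\mathbb E|x_i-y_j|^2.$$
By (8), $z_1+z_2+z_3\le1$. Define the Cauchy matrix $C_{ij}=\bar u_iv_j/\lambda_{ij}$. Then
$$1=\sum_{i,j}C_{ij}\,(E-aN_SX-bXN_T)_{ij}.\tag{10}$$

Row $i$ of $C$ has norm at most $|u_i|/\delta$. By (9) and Cauchy–Schwarz, the $N_S$ term in (10) has modulus at most
$$a\sum_{i=1}^p|u_i|s_i\,\delta^{i-1}\sqrt{1-\xi^{k-i}}\le\sqrt{z_1aP_p(\xi)}.$$
Likewise the $N_T$ term has modulus at most $\sqrt{z_2bP_q(\eta)}$.

The $E$ term has modulus at most $\varepsilon\|C\|_1$. The $2\times2$ minors of $C$ are
$$\bar u_i\bar u_{i'}v_jv_{j'}\,\frac{ab\,(x_i-x_{i'})(y_j-y_{j'})}{\lambda_{ij}\lambda_{ij'}\lambda_{i'j}\lambda_{i'j'}}.$$
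Summing their squared moduli gives
$$\|\wedge^2C\|_2\le\frac{ab}{r^2}\sqrt{\operatorname{Var}(x_i)\operatorname{Var}(y_j)}\le\frac{\mu z_3}{2r^2}.$$
The rank of $\wedge^2C$ is at most $\binom l2\le q^2$. Hence
$$\|C\|_1^2=\|C\|_2^2+2\|\wedge^2C\|_1\le\frac1r\Big(1+\frac{q\mu z_3}r\Big).$$
By $\tau\le V$ and (5),
$$\varepsilon\|C\|_1<\tau\Big(1+\frac{q\mu z_3}{2r}\Big)\le\tau+\tfrac12z_3(1-V).$$
So (10) yields
$$1-\tau<\tfrac12z_3(1-V)+\sqrt{z_1aP_p(\xi)}+\sqrt{z_2bP_q(\eta)}.\tag{11}$$

### 4.3. Case 1: inequality (I) holds

By Cauchy–Schwarz and $\tau\le V$, the right side of (11) is at most
$$(1-\tau)\big(\tfrac12z_3+\sqrt{1-z_3}\big)\le1-\tau,$$
a contradiction.

This case includes $p=q$. Indeed, then $\tau=r^p$ and $a\xi^p+b\eta^p\ge r^p$, so (I) follows from (6). By Lemma 6, we may assume from now on that $p>q$ and that (II) holds.

### 4.4. Case 2: $a(1-\xi)\le1-\delta$

By (6) and AM–GM, twice the right side of (11) is at most
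$$\big[z_1(1-U)+(z_2+z_3)(1-V)\big]+\big[1-a\xi^{\bar p}-b\eta^q\big].$$
We show that each bracket is at most $1-\tau$, which contradicts (11).

We have $z_1\le1/(1+\delta)$ and $V-U=(V-\tau)(1+\delta^{p-q})$. So the first bracket is at most $1-V+z_1(V-U)\le1-\tau$. It remains to prove
$$a\xi^{\bar p}+b\eta^q\ge\tau.\tag{12}$$

If $\xi\le\eta$, Chebyshev's sum inequality and Jensen's inequality give
$$a\xi^{\bar p}+b\eta^q\ge a\xi^p+b\eta^q\ge(a\xi^q+b\eta^q)(a\xi^{p-q}+b)\ge r^q\delta^{p-q}=\tau.$$
If $\bar p\le q$, the left side of (12) is at least $r^q\ge\tau$.

Suppose finally that $\xi>\eta$ and $\sigma:=\bar p-q>0$. By continuity we may assume $\eta>0$. Put
$$r_1=a\xi+b\eta,\qquad a'=a\xi/r_1,\qquad b'=b\eta/r_1.$$
Concavity of $H$ gives $\xi^{a'}\eta^{b'}\ge r_1$. Since $\xi\ge r_1\ge r\ge1/e$, we have $H(\xi)\le H(r_1)$, that is, $\xi^{a'}\ge r_1^a$. By weighted AM–GM,
$$a\xi^{\bar p}+b\eta^q=r_1(a'\xi^{\bar p-1}+b'\eta^{q-1})\ge r_1(\xi^{a'}\eta^{b'})^{q-1}\xi^{a'\sigma}\ge r^{q+a\sigma}.$$
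By (7), $\sigma\le(p-q)/(1+\delta^p)$. Also $2a\le1+\delta^p$. Hence $2a\sigma\le p-q$, and (12) follows.

### 4.5. Case 3: $a(1-\xi)>1-\delta$

Here we invert each matrix $L_j=aS+by_j$ exactly. Define $\zeta$ by $a(1-\xi)=\mu(1-\zeta)$. By (8) and (II),
$$0\le\zeta\le\frac\delta{1+\delta}\le\frac12,\qquad\bar q\,\zeta\le pU.\tag{13}$$
Put $m_j=bt_j^2$ and $g_j=1-m_j=a+b|y_j|^2$. By (8) with $i=1$, there are numbers $1\ge\chi_1\ge\dots\ge\chi_l\ge0$ with
$$m_j=\mu\zeta\chi_j,\qquad ab|x_1-y_j|^2\le\mu\zeta(1-\chi_j).$$
Set
$$\chi=\frac1q\sum_{j=2}^l\chi_j,\qquad G=\sum_j|v_j|^2g_j^p\in(0,1].$$
Write $E_j$ for the columns of $E$. Then $1=u^*Xv=\Sigma_1-\Sigma_2$, where
$$\Sigma_1=\sum_jv_j\,u^*L_j^{-1}E_j,\qquad\Sigma_2=b\sum_jv_j\,u^*L_j^{-1}\mathrm{col}_j(XN_T).$$

**Estimate of $\Sigma_1$.** We apply Lemma 5 with $x=x_1$, $y=y_j$ and
$$\kappa_j=\min\big\{1,\ \tfrac\mu r(1-\chi_j)\big\}.$$
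The value $\kappa=1$ is always admissible. So it suffices to check that $b\xi+a|y_j|^2\ge r\zeta$, and this follows from
$$1-\tfrac ba\mu(1-\zeta)-\tfrac ab\mu\zeta-r\zeta\ge0.$$
The left side is affine in $\zeta$, so we check $\zeta=0$ and $\zeta=\frac12$. Since $|a-b|\le\delta^{p+q+1}\le r^2$, these two cases follow from
$$\mu\frac ba\le\frac{1+r^2}{1+r}\le1,\qquad\mu\Big(\frac ab+\frac ba-1\Big)\le\frac{1+3r^4}{1+r+r^2+r^3}\le1.$$

The vector $f$ of Lemma 5 does not depend on $j$. Hence $\sum_j|f^*E_j|^2\le\varepsilon^2$. As $\kappa_1$ is the least $\kappa_j$,
$$\sum_j\big((1-\kappa_j)|f^*E_j|^2+\kappa_j\|E_j\|^2\big)\le\varepsilon^2\Big(1+\sum_{j\ge2}\kappa_j\Big)\le\varepsilon^2\Big(1+\frac{q\mu}r(1-\chi)\Big).$$
We have $|\det L_j|^2\ge r^k$ and $\varepsilon^2r^{-k}<V$. Lemma 5, Cauchy–Schwarz and (5) give
$$|\Sigma_1|<\sqrt G\,\sqrt{1-(1-V)\chi}.\tag{14}$$

**Estimate of $\Sigma_2$.** By (3), $\|L_j^{-1}\|^2\le r^{-k}g_j^p$. By (9), and because the $\chi_j$ decrease,
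$$b^2\|\mathrm{col}_j(XN_T)\|^2\le r^jm_j\sum_{j'>j}m_{j'}\le r^jm_j(l-j)\mu\zeta\chi.$$
Also $pm_jg_j^p\le1-g_j^p$. Cauchy–Schwarz and (13) now give
$$|\Sigma_2|^2\le(1-G)\frac{\mu\zeta\chi}{pU}\sum_{j=1}^qr^{j-1}(l-j)=(1-G)\frac{\bar q\zeta}{pU}(1-V)\chi\le(1-G)(1-V)\chi.$$

Combining this with (14), we obtain
$$1<\sqrt G\sqrt{1-(1-V)\chi}+\sqrt{1-G}\sqrt{(1-V)\chi}\le1.$$
This contradiction completes the induction. ∎

## 5. Proof of Lemma 6

Put $\rho=V/\tau=\delta^{q-p}>1$, and let
$$Q=\frac{1-aP_p(\xi)-bP_q(\eta)}\tau=\frac a\rho\Big(1+\mu\sum_{j=1}^p(\xi/r)^j\Big)+b\rho\Big(1+\mu\sum_{j=1}^q(\eta/r)^j\Big).$$
Inequality (I) says that $Q\ge2-\tau$.

### Step 1. Eliminating $\xi$ and $\eta$

Let $F$ be the piecewise linear function on $[0,\infty)$ with $F(j)=j(j+1)/2$ at the integers. It is increasing and convex. On $[j,j+1]$ it equals $(j+1)(t-j/2)$, so $F(t)/t^2$ is nonincreasing.

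For $w\ge0$ and real $p'\in[0,p]$ we have
$$\sum_{j=1}^pw^j\ge p'+F(p')(w-1).$$
To see this, sum Bernoulli's inequality $w^j\ge1+j(w-1)$ with weights $\min\{1,\max\{0,p'-j+1\}\}$.

Apply this to both sums in $Q$. If $p'\in[0,p]$ and $q'\in[0,q]$ satisfy $F(p')=\rho^2F(q')$, then $a\xi+b\eta\ge r$ yields
$$Q\ge\frac a\rho(1+\mu p')+b\rho(1+\mu q').\tag{15}$$

**Suppose first that $F(p)<\rho^2F(q)$.** We show that (I) holds. Put $N=p+q$. By AM–GM and concavity of $t/(t+2)$,
$$r^{p-q}<\prod_{j=q}^{p-1}\frac j{j+2}\le\Big(\frac{N-1}{N+3}\Big)^{p-q}.$$
Hence $\mu>4/(N+3)$, and
$$\gamma:=|a-b|\le\Big(\frac{N-1}{N+3}\Big)^{(N+1)/2}\le e^{-2}<\frac15.$$
In particular $b\ge2/5$, so
$$\mu p\Big(a+b\frac{p+1}{q+1}\Big)\ge\frac{4(q+1)}{2q+4}\cdot\frac{q+7/5}{q+1}\ge\frac85.$$
Take $p'=p$ in (15). Convexity of $F$ gives $\rho^2q'\ge p(p+1)/(q+1)$. Therefore $Q\ge(a+\frac85)/\rho+b\rho$, and
$$Q^2\ge4b(a+\tfrac85)\ge(1-\gamma)(\tfrac{21}5+\gamma)\ge(2-\gamma)^2\ge(2-\tau)^2.$$

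**Suppose instead that $F(p)\ge\rho^2F(q)$.** Take $q'=q$. Since $F(t)/t^2$ is nonincreasing, $p'\ge\rho q$. So (15) gives
$$Q\ge\frac a\rho+b\rho+\mu q(a+b\rho)=2-\tau+(\rho-1)\Gamma,$$
where
$$\Gamma=b(2-V)-\frac a\rho-\tau+\omega\Big(b+\frac1{\rho-1}\Big),\qquad\omega=\mu q-1+V.$$

Combining the two cases, **(I) holds whenever $\Gamma\ge0$.** By Bernoulli's inequality, $\omega\ge0$, and $\omega\ge(1-\sqrt V)^2$ if $q\ge2$.

### Step 2. Regions where (I) holds

Since $|a-b|\le\tau$,
$$2\Gamma\ge(1-\tau)(2-V)-\tau(1+\tau)/V-2\tau.$$
The right side is decreasing in $\tau$ and concave in $V$. This gives the first two regions.

**(R1) $\tau\le\frac15$ and $V\ge\frac56$.** Here $2\Gamma\ge\frac65-\frac45V-\frac6{25V}$, which is positive at $V=\frac56$ and at $V=1$.

**(R2) $\tau\le\frac14$ and $\frac12\le V\le\frac56$.** Here $2\Gamma\ge1-\frac34V-\frac5{16V}$, which vanishes at both endpoints.

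For the next two regions put $z=1-1/\rho\in(0,1)$.

**(R3) $q\ge2$, $\tau\le\frac27$ and $V\le\frac12$.** Here $b\ge\frac5{14}$ and $\omega\ge\frac1{12}$, so
$$\Gamma\ge-\frac{25}{56}+\frac{9z}{14}+\frac1{12z}\ge\frac{\sqrt{672}-25}{56}>0.$$

**(R4) $q\ge2$ and $V\le\frac49$.** Here $\omega\ge\frac19$ and $\tau\le\frac49(1-z)$. Using $|a-b|\le\tau$,
$$\Gamma\ge\frac{13}{18}-\frac{1-z}2-\frac73\tau+\frac1{9z}\ge-\frac{22}{27}+\frac{83z}{54}+\frac1{9z}\ge\frac{\sqrt{498}-22}{27}>0.$$

**(R5) $q=1$, and either $p\ge3$, $r\le0.52$, or $p=2$, $r\le0.4$.** Using $|a-b|\le\delta^{p+2}$,
$$2\Gamma\ge(1-\delta^{p+2})(2-r)-(1+\delta^{p+2})\delta^{p-1}-2\delta^{p+1}.$$
This is decreasing in $\delta$ and increasing in $p$. It exceeds $0.02$ at $(p,r)=(3,0.52)$, and exceeds $0.1$ at $(2,0.4)$.

**(R6) $q=1$, $p=2$ and $0.4\le r\le0.45$.** Here we verify (I) directly. Since $b(1-\eta)\le\mu-a(1-\xi)$ and $a\le(1+r^2)/2$,
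$$aP_2(\xi)+bP_1(\eta)\le\mu^2+\mu a(1-\xi)(r+\xi)\le\mu^2+\tfrac18\mu(1+r^2)(1+r)^2.$$
This is at most $(1-\delta^3)^2$ provided
$$\tfrac18(1+\delta)(1+r^2)(1+r)^2\le2r-r^2-r^{5/2}.$$
The left side increases with $r$ and is below $0.53$ at $r=0.45$. The right side is concave and exceeds $0.53$ at both endpoints.

### Step 3. Outside these regions, (II) holds

If $q=1$, then $r>0.45$. If $q\ge2$, then $r\ge V>4/9$. In both cases $r>1/e$. It remains to prove $pU\ge\bar q\delta/(1+\delta)$.

We first record a bound. Suppose $V\ge V_0\ge1/e$ and $\tau\ge\tau_0$. Then $\tau_0^2/V\le U\le V$. Since $pU/q=H(U)/\log(1/V)$, concavity of $H$ gives
$$\frac{pU}q\ge\min\Big\{V,\ \frac{\tau_0^2\log(V/\tau_0^2)}{H(V)}\Big\}.$$
Both entries increase with $V$. Evaluating them at $V_0$ gives the following table.

| $V_0$ | $\tau_0$ | lower bound for $pU/q$ |
|---|---|---|
| $4/9$ | $2/7$ | $0.38$ |
| $1/2$ | $1/4$ | $3/8$ |
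| $5/6$ | $1/5$ | $0.79$ |

**The case $q\ge2$.** Outside (R1)–(R4), some row of the table applies. Hence $pU\ge3q/8$.

If $q\ge3$, then $\delta^q>2/3$ and (7) give $\bar q\le(3q+2)/5\le3q/4$. This suffices, since $\delta/(1+\delta)\le1/2$.

If $q=2$, we need
$$\frac{2+r}{1+r}\cdot\frac\delta{1+\delta}\le\frac34.$$
This is equivalent to $(1-\delta)(3-2\delta+r)\ge0$, which is true.

**The case $q=1$.** Now $\bar q=1$, and we need
$$p\,\delta^{2p-1}(1+\delta)\ge1.\tag{16}$$
The left side increases with $\delta$. It exceeds $1.008$ at $(p,r)=(2,0.45)$, and exceeds $1.006$ at $(3,0.52)$. This settles $p=2$ and $p=3$.

Let $p\ge4$, so that $V=r>0.52$. Outside (R1) and (R2), either the last row of the table applies or $\tau>1/4$. In the first case $pU>1/2$, which implies (16). In the second case $\delta>4^{-1/(p+1)}$, so
$$p\,\delta^{2p-1}(1+\delta)\ge2p\,\delta^{2p-1/2}\ge\frac p8\,2^{5/(p+1)}.$$
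The last expression increases with $p$ and equals $1$ at $p=4$. ∎

This completes the proofs of Theorems 3 and 1.

## 6. Roots of polynomials, and sharpness

### Proof of Theorem 2

Let $\alpha_i$ and $\beta_j$ be the roots of $f$ and $g$, and assume $d=d(f,g)>0$. Choose $I,J$ as in (2), with $\delta=d$. For $I'\subseteq I$, $J'\subseteq J$ and a polynomial $h$, let $\Lambda_{I',J'}(h)$ be the sum of the residues of
$$\frac{h(z)}{\prod_{i\in I'}(z-\alpha_i)\prod_{j\in J'}(z-\beta_j)}$$
at the points of the set $\{\beta_j:j\in J\}$. Put $N=|I'|+|J'|$. We claim that
$$|\Lambda_{I',J'}(z^m)|\le\tfrac12(2/d)^{N-1}R^m\qquad(0\le m\le N-2).\tag{17}$$

If $J'$ is empty, the left side is zero. If $I'$ is empty, it is again zero, being the sum of all residues of a rational function that is $O(z^{-2})$ at infinity. If $|I'|=|J'|=1$, it is at most $1/d$.

In the remaining cases, choose a factor $z-\alpha$ from the first product and a factor $z-\beta$ from the second. Use
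$$\frac{z^e}{(z-\alpha)(z-\beta)}=\frac1{\alpha-\beta}\Big(\frac{\alpha^e}{z-\alpha}-\frac{\beta^e}{z-\beta}\Big),\qquad e=\min(m,1).$$
This reduces $(N,m)$ to $(N-1,m-e)$ at the cost of a factor at most $2R^e/d$. So (17) follows by induction.

Now $\Lambda_{I,J}(g)=0$, because the poles at the $\beta_j$ cancel. Also $\Lambda_{I,J}(f)=1$, because the poles at the $\alpha_i$ cancel and the function is asymptotic to $1/z$ at infinity. Applying (17) with $N=n+1$ gives
$$1=\Lambda_{I,J}(f-g)\le\tfrac12(2/d)^n\sum_{j=1}^n|a_j-b_j|R^{n-j}.\qquad∎$$

### Sharpness for small perturbations

Let $n=2m+1\ge3$ and $t>0$, and put
$$f(z)=n\int_{-t}^z(w^2-t^2)^m\,dw,\qquad g=f-f(t).$$
Both polynomials are monic of degree $n$. The polynomial $f$ has a root of multiplicity $m+1$ at $-t$, and $g$ has one at $t$. Hence $d(f,g)\ge2t$. The beta integral gives
$$|f(t)|=(2t)^n\Big/\binom{2m}m\le n\,2^{1-n}(2t)^n.$$
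So for odd $n$, the constant in Theorem 2 cannot be lower than $n^{-1/n}2^{1-1/n}$. This tends to $2$.

The companion matrices $A_t,B_t$ of $f,g$ satisfy $\|A_t-B_t\|=|f(t)|$, and their norms tend to $1$ as $t\to0$. Therefore
$$\liminf_{t\to0}\frac{d(A_t,B_t)}{(\|A_t\|+\|B_t\|)^{1-1/n}\|A_t-B_t\|^{1/n}}\ge n^{-1/n}.$$
Thus $1$ remains the best dimension-free constant in Theorem 1 even for arbitrarily small perturbations.
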